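# Sharp $L^p$ bounds for spectral clusters of Lipschitz and Hölder metrics in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the optimal $L^2\to L^p$ bounds for spectral clusters of Lipschitz metrics, in every dimension and for every $2\le p\le\infty$, with no loss at the critical exponent. This settles a problem left open by Koch, Smith and Tataru. We also determine the optimal exponent for $C^s$ metrics for all $0<s<2$ and all $p$, and we extend the Smith–Sogge estimates on manifolds with boundary in dimensions $n\ge5$.

## 1. Introduction

Let $M$ be a smooth compact manifold without boundary, of dimension $n\ge2$, with a smooth volume form. Let $g$ be a positive definite form on $T^*M$ and $\rho$ a positive function, both of class $C^s$ with $0<s<2$. Throughout, $C^1$ means Lipschitz. Consider the eigenfunctions
$$\operatorname{div}(g\,d\phi_j)+\lambda_j^2\rho\,\phi_j=0 .$$
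Put $\bar s=\min(s,1)$. For $\lambda\ge1$, let $\Pi_\lambda$ be the orthogonal projection in $L^2(\rho\,dx)$ onto the span of the $\phi_j$ with $\lambda\le\lambda_j\le\lambda+\lambda^{1-\bar s}$. Write $\gamma=\frac12-\frac1p$ and
$$\Gamma_s(p)=\max\Big\{\Big(\frac{2(n-1)}{2+s}+1-\bar s\Big)\gamma,\ \ n\gamma-\frac{\bar s}2\Big\}.$$
The two expressions agree at
$$p_s=\frac{2(n+1+\sigma)}{n-1},\qquad \sigma=\min\Big(s,\frac2s-1\Big).$$
The problem is to decide whether
$$\|\Pi_\lambda\|_{L^2\to L^p}\lesssim\lambda^{\Gamma_s(p)}. \tag{1}$$

### Previous results

The sharp bounds are due to Sogge [So] for smooth coefficients and to Smith [Sm1] for $C^{1,1}$ coefficients. For $s<2$, with $q_n=\frac{2(n+1)}{n-1}$, the following was known.

* Smith [Sm2] (for $s\ge1$) and Koch–Smith–Tataru [KST1] (for $s<1$) proved (1) for $2\le p\le q_n$ and for $p=\infty$. These bounds are sharp [So, SS1, KST1]. We will use the case $p=\infty$:
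$$\|\Pi_\lambda\|_{L^2\to L^\infty}\lesssim\lambda^{(n-\bar s)/2}. \tag{2}$$
* For $s=1$ and $n=2$, Koch–Smith–Tataru [KST3], improving on [KST2], proved (1) for $p>8$. For $6<p\le8$ they proved it with a logarithmic loss, equal to $(\log\lambda)^{3/2}$ at $p=8$.
* For $s=1$ and $n\ge3$, they proved (1) for $p>\frac{6n-2}{n-1}$, and left the range $q_n<p\le\frac{6n-2}{n-1}$ open.
* For $s\ne1$, I know of no sharp bound in the range $q_n<p<\infty$. See [CNS] for a recent account.

### New results

**Theorem 1.** *If $g$ and $\rho$ are Lipschitz, then (1) holds for all $n\ge2$ and all $2\le p\le\infty$. That is,*
$$\|\Pi_\lambda\|_{L^2\to L^p}\lesssim\begin{cases}\lambda^{\frac{2(n-1)}3(\frac12-\frac1p)},&2\le p\le\frac{2(n+2)}{n-1},\\[2pt] \lambda^{n(\frac12-\frac1p)-\frac12},&\frac{2(n+2)}{n-1}\le p\le\infty.\end{cases}$$

**Theorem 2.** *For all $0<s<2$ and $n\ge2$, (1) holds for every $p\in[2,\infty]$ other than $p_s$. At $p=p_s$ it holds with $L^{p,\infty}$ in place of $L^p$.*

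**Corollary 3.** *On a smooth compact Riemannian manifold with boundary, the unit-width Dirichlet and Neumann spectral projections have $L^2\to L^p$ norm $O(\lambda^{n\gamma-1/2})$ for $p\ge\frac{2(n+2)}{n-1}$.*

The corollary follows from Theorem 1 by doubling. In boundary normal coordinates the doubled metric is Lipschitz, and eigenfunctions extend by odd or even reflection. For general boundaries, Smith and Sogge [SS2] obtained $p\ge8$ for $n=2$, $p\ge5$ for $n=3$, and $p\ge4$ for $n\ge4$. The corollary is therefore new for $n\ge5$. It does not reach their conjectured range $p\ge\frac{6n+4}{3n-4}$. I also do not prove the strong bound at $p_s$ when $s\neq1$.

The exponent $\Gamma_s(p)$ is optimal for every $p$. Its first expression is a lower bound by sharpness for $p\le q_n$ and log-convexity of $L^p$ norms. Its second expression is a lower bound by sharpness of (2), because Nash's heat kernel bound gives $\|\Pi_\lambda\|_{2\to\infty}\lesssim\lambda^{n/p}\|\Pi_\lambda\|_{2\to p}$.

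### Method

Ascanelli and Coriasco [AC], following Kumano-go [Ku], solve first-order systems with diagonal principal part by a series of multi-products. A product of $k$ factors costs $C^k$, the time integration gains $1/k!$, and the estimates hold in Sobolev spaces weighted in both position and frequency.

In Section 3 we use a similar series, the standard Dyson expansion, for the system satisfied by the position and frequency moments of a wave packet. It gives localization to infinite order, and hence a kernel bound, on time intervals much longer than those on which the usual dispersive estimate holds. In Section 4 we choose the length of the interval and the smoothing of the metric according to the *height of the level set* being estimated. This proves Theorem 2. For $s=1$, the relation between smoothing scale, angle and time is the one in [KST2], which credits [GT].

Sections 5–7 sum over the heights when $s=1$. They use an interaction functional in the spirit of [PV], a Whitney decomposition as in [TVV], and Carleson measures.

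## 2. Reduction to a first-order equation

Put $h=\lambda^{-1}$, $d=n-1$ and $T_1=h^{1-\bar s}$. By (2) we may assume that $h$ is small. We write $\|\cdot\|$ for the $L^2(\mathbb R^d)$ norm. A function has *frequencies in $K$* if its Fourier transform is supported in $h^{-1}K$. The word *spectrum* refers to the unscaled Fourier support.

Our symbols $c(t,x,\xi)=\sum_{k\in\mathbb Z^d}c_k(t,x)e^{ik\cdot\xi}$ are periodic in $\xi$. The notation $c=O(K)$ means $|\partial_\xi^\alpha c|\le C_\alpha K$ for all $\alpha$. The Weyl quantization is
$$c^wf(x)=\sum_kc_k(t,x+hk/2)\,f(x+hk).$$
It has norm $\lesssim K$ if $c=O(K)$, and it is self-adjoint if $c$ is real. Moreover,
$$[x_j,c^w]=ih(\partial_{\xi_j}c)^w,\qquad[hD_j,c^w]=-ih(\partial_{x_j}c)^w.$$

Let $a$ be a real symbol such that every $\partial_\xi^\alpha a$ is bounded in $C^s_{t,x}$, and
$$\partial_\xi^2a\ge\tfrac12\,\mathrm{Id}\qquad\text{for }|\xi|\le\tfrac12. \tag{3}$$
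Set
$$L=\partial_t+ih^{-1}a^w,\qquad\|v\|_I=\|v\|_{L^\infty(I;L^2)}+\|Lv\|_{L^1(I;L^2)}.$$

**Proposition 4.** *Let $J$ be an interval of length $T_1$. Suppose that $u(t)$ has frequencies in $|\xi|\le\frac18$ and that $\|u\|_{L^\infty(J;L^2)}+T_1^{1/2}\|Lu\|_{L^2(J;L^2)}\le1$. Then:*

*(a) $|\{(t,x)\in J\times\mathbb R^d:|u|>\alpha\}|\lesssim h^{-1-\sigma}\alpha^{-p_s}$ for all $\alpha>0$.*

*(b) If $s=1$, then $\int_{J\times\mathbb R^d}|u|^{2+6/d}\lesssim h^{-2}$.*

**Deduction of Theorems 1 and 2.** By interpolation with $p=2$ and with (2), it suffices to treat $p=p_s$.

Multiply a normalized cluster by a cutoff to a small coordinate patch, and call the result $u$. After a linear change of variables and an extension of the coefficients, we may assume that $g$ and $\rho$ are bounded in $C^s(\mathbb R^n)$ and that $\|g-\mathrm{Id}\|_\infty+\|\rho-1\|_\infty\le\epsilon_0$, with $\epsilon_0$ small. Let $P=hD_jg^{jk}hD_k-\rho$. In semiclassical Sobolev norms,
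$$\|u\|_{H_h^1}\lesssim1,\qquad\|Pu\|_{H_h^{-1}}\lesssim h^{\bar s}.$$
For $\psi\in C_c^\infty(\mathbb R^n)$, Schur's test shows that $[\psi(hD),g]$ and $[\psi(hD),\rho]$ have norm $O(h^{\bar s})$. Hence $\psi(hD)u$ satisfies the same two bounds.

Take $\psi$ supported near the unit sphere and equal to $1$ on a smaller neighborhood of it. Then $w=(1-\psi(hD))u$ satisfies
$$\|w\|_{H^1_h}\lesssim\|(|hD|^2-1)w\|_{H_h^{-1}}\lesssim h^{\bar s}+\epsilon_0\|w\|_{H_h^1}.$$
Thus $\|w\|_{L^2}\lesssim h^{\bar s}$. Together with (2), this gives $\|w\|_{L^p}\lesssim\lambda^{n\gamma-\bar s/2-\bar s/p}$, which is acceptable.

Split $\psi(hD)u$ into finitely many pieces $v$, each with frequencies in a ball of radius $\frac18$ centered on the sphere. Rotate so that the center is $(\xi_0,\xi)=(1,0)$, and write $z=(t,x)$. For $|\xi|\le\frac34$, the symbol $P(z,\xi_0,\xi)$ has a simple root $\xi_0=-a(z,\xi)$ that is close in $C^2_\xi$ to $\sqrt{1-|\xi|^2}$. Cutting $a$ off outside $|\xi|\le\frac12$ and periodizing gives a symbol as above.

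Let $e=\tilde\psi\,(\xi_0+a)/P$, where $\tilde\psi=1$ on our ball and is supported in its double. The operator $e(z,hD)hD_j\circ g^{jk}$ differs from the left quantization of the product symbol by an operator with kernel $O(h^{-n}\langle(z-z')/h\rangle^{-n-2}|z-z'|^{\bar s})$. The same holds for $e(z,hD)\circ\rho$. Also $\|a^w-a(z,hD_x)\|\lesssim h^{\bar s}$. Therefore
$$(hD_t+a^w)v=e(z,hD)Pv+O_{L^2}(h^{\bar s}),$$
and so $\|v\|_{L^2(\mathbb R^n)}+T_1\|Lv\|_{L^2(\mathbb R^n)}\lesssim1$.

Partition $\mathbb R$ into intervals $J$ of length $T_1$. By the energy inequality, the norms of $v$ appearing in Proposition 4 have $\ell^2$ sum $\lesssim T_1^{-1/2}$. The proposition thus bounds $\|v\|_{L^{p,\infty}}$, and $\|v\|_{L^p}$ if $s=1$, by a constant times
$$T_1^{-1/2}\lambda^{(1+\sigma)/p_s}=\lambda^{\Gamma_s(p_s)}.\qquad\square$$

## 3. A kernel bound

Fix a real even $\varphi$ with $\hat\varphi\in C_c^\infty(B(0,1))$ and $\hat\varphi=1$ near $0$. A subscript $\ell$ on a coefficient denotes convolution in $x$ with $\ell^{-d}\varphi(\cdot/\ell)$.

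Let $\theta_0=h^{s/(2+s)}$. For $\theta_0\le\theta\le1$ put
$$m=h/\theta,\qquad r=\theta^{2/s},\qquad T=T_1\theta^\sigma,\qquad\tau=h\theta^{-2}.$$
Then $m\le r$ and $\theta/T=\max(r^{s-1},m^{s-1})$. Set $b=a_m$, $a^0=a_r$ and $a^1=b-a^0$. The standard mollifier estimates give
$$\begin{gathered}a-b=O(m^s)=O(h/T),\qquad a^1=O(\theta^2),\qquad\partial_xa^1=O(\theta/T),\\ \partial_xa^0=O(T^{-1}),\qquad\partial_x^2a^0=O(r^{s-2})=O(T^{-2}).\end{gathered}\tag{4}$$
By Bernstein's inequality, each further $x$-derivative of $a^0$ or $a^1$ costs at most $m^{-1}$.

Let $S(t,t')$ be the unitary propagator of $L_b=\partial_t+ih^{-1}b^w$. It preserves the Schwartz class, since $b^w$ is bounded on every weighted Sobolev space. Fix $\chi\in C_c^\infty(B(0,\frac13))$ with $\chi=1$ on $|\xi|\le\frac14$.

**Lemma 5.** *There is $c_0>0$ such that*
$$\|S(t,t')\chi(hD)\|_{L^1\to L^\infty}\lesssim m^{-d}\qquad\text{for }\tau\le|t-t'|\le c_0T.$$

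*Proof.* By symmetry we work on $[t',t'+\Delta]$, where $\tau\le\Delta\le c_0T$. Put $\ell=\theta\Delta\ge m$.

Write $\chi=\sum_\nu\chi_\nu$, where the $\chi_\nu$ are bumps at scale $\theta$ centered at $\theta$-separated points $\nu\in B(0,\frac13)$. Fix $y$ and let $f_\nu(t)=S(t,t')\chi_\nu(hD)\delta_y$. Let $(x_\nu(t),\xi_\nu(t))$ be the Hamiltonian trajectory of $a^0$ that starts at $(y,\nu)$ at time $t'$. Let $Z_1,\dots,Z_{2d}$ be the components of
$$X=\frac{x-x_\nu(t)}\ell,\qquad\Xi=\frac{hD-\xi_\nu(t)}\theta .$$

*Step 1: commutators.* Let $\mathcal B$ be the algebra of families of operators that are uniformly bounded on $L^2$, together with each of their iterated commutators with the $Z_j$. It contains multiplication by any function whose derivatives of order $\beta$ are $O(m^{-|\beta|})$. It also contains translations by vectors of length at most $h|k|$, with bounds polynomial in $k$. Let $\mathcal A$ be the set of operators $B_0+\sum B_jZ_j$ with $B_j\in\mathcal B$.

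Suppose that $c=O(1)$, that $\partial_xc=O(1/T)$, and that $c$ has $x$-spectrum in $B(0,1/m)$. Write
$$c^w-c(t,x_\nu,\xi_\nu)=\sum_k\big(c_k(x+\tfrac{hk}2)-c_k(x_\nu)\big)e^{ik\cdot hD}+\sum_kc_k(x_\nu)\big(e^{ik\cdot hD}-e^{ik\cdot\xi_\nu}\big).$$
Apply the fundamental theorem of calculus to each difference. The first sum lies in $(\ell/T)\mathcal A$ and the second in $\theta\mathcal A$. Since $\ell/T\le\theta$, the total lies in $\theta\mathcal A$.

By (4), this applies to $c=\partial_\xi a^0$ and to $c=T\partial_xa^0$. Also $(\partial_\xi a^1)^w$ and $T(\partial_xa^1)^w$ lie in $\theta\mathcal B$. Therefore
$$[L_b,X]=\ell^{-1}\big((\partial_\xi b)^w-\dot x_\nu\big)\in\Delta^{-1}\mathcal A,\qquad[L_b,\Xi]=-\theta^{-1}\big((\partial_xb)^w+\dot\xi_\nu\big)\in\Delta^{-1}\mathcal A.$$

*Step 2: the series.* Let $\mathbf f$ be the vector of all $Z_{j_1}\cdots Z_{j_l}f_\nu$ with $0\le l\le2d+1$. Commute $L_b$ through each product and move the factors from $\mathcal B$ to the left. This gives a closed system with diagonal principal part,
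$$L_b\mathbf f=R(t)\mathbf f,\qquad\|R(t)\|\le C/\Delta.$$
Its solution is
$$\mathbf f(t)=\sum_{k\ge0}\int_{t'<t_1<\dots<t_k<t}S(t,t_k)R(t_k)S(t_k,t_{k-1})\cdots R(t_1)S(t_1,t')\,\mathbf f(t')\,dt_1\cdots dt_k.$$
The $k$-th term has norm at most $C^k\|\mathbf f(t')\|/k!$. Since $\ell\ge m$, we have $\|\mathbf f(t')\|\lesssim m^{-d/2}$, and hence $\|\mathbf f(t)\|\lesssim m^{-d/2}$. Sobolev's inequality at scale $m$ reads $\|f\|_\infty\lesssim m^{-d/2}\sum_{|\beta|\le d}\|\Xi^\beta f\|$. Applying it to $X^\alpha f_\nu$ for $|\alpha|\le d+1$ gives
$$|f_\nu(t,x)|\lesssim m^{-d}\big\langle(x-x_\nu(t))/\ell\big\rangle^{-d-1}. \tag{5}$$

*Step 3: summation.* If $\theta$ is bounded below, there are $O(1)$ indices $\nu$ and we are done. So assume $\theta$ is small. Since $a^0-a=O(\theta^2)$, (3) gives $\partial_\xi^2a^0\ge\frac13\mathrm{Id}$ for $|\xi|\le\frac12$. By (4), the trajectories stay in this region if $c_0$ is small. By (4) and Gronwall's inequality,
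$$T^{-1}|x_\nu-x_{\nu'}|+|(\xi_\nu-\xi_{\nu'})-(\nu-\nu')|\lesssim c_0|\nu-\nu'|.$$
It follows that $(\nu-\nu')\cdot(\dot x_\nu-\dot x_{\nu'})\ge(\frac13-Cc_0)|\nu-\nu'|^2$. For small $c_0$, the points $x_\nu(t'+\Delta)$ are therefore $\ell/4$-separated. Summing (5) over $\nu$ proves the lemma. $\square$

## 4. Level sets

**Lemma 6.** *Let $\theta_0\le\theta\le1$, let $I$ be a bounded interval, and let $E\subset I\times\mathbb R^d$. If $v(t)$ has frequencies in $|\xi|\le\frac14$, then*
$$\int_E|v|^2\le C_*\Big[\Big(1+\frac{|I|}T\Big)h\theta^{-2}+(\theta/h)^d|E|\Big]\|v\|_I^2. \tag{6}$$
*If $s=1$, then (6) holds for every $\theta>0$, with $T=\max(\theta,\theta_0)$.*

*Proof.* By subdividing $I$, we may assume $|I|\le c_0T$. Then (4) gives $\|L_bv\|_{L^1(I;L^2)}\lesssim\|v\|_I$. Since $v=\chi(hD)v$, Duhamel's formula and Minkowski's inequality reduce the claim to
$$\|U\|^2\lesssim\tau+m^{-d}|E|,\qquad Uf=1_E\,\chi(hD)S(t,t_0)f.$$
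Split $UU^*$ into the parts $|t-t'|\le\tau$ and $|t-t'|>\tau$. The first has norm $O(\tau)$ by unitarity. By Lemma 5, the second has a kernel of size $O(m^{-d})$ on $E\times E$, so its norm is $O(m^{-d}|E|)$.

Now let $s=1$, so that $\theta_0=h^{1/3}$. For $\theta>1$, (6) follows from Bernstein's inequality. For $\theta<\theta_0$, it follows from $\int_E|v|^2\le|I|\,\|v\|_I^2$ and $h\theta^{-2}\ge\theta_0$. $\square$

**Proof of Proposition 4(a).** We have $\|u\|_J\le1$. Let $E=\{|u|>\alpha\}$, a set of finite measure, and define $\theta$ by $\alpha^2=2C_*(\theta/h)^d$.

If $\theta_0\le\theta\le1$, the last term of (6) can be absorbed on the left. Since $|J|/T=\theta^{-\sigma}$, we obtain
$$\alpha^2|E|\lesssim h\theta^{-2-\sigma}.$$
This inequality also holds for $\theta<\theta_0$, because $\alpha^2|E|\le T_1=h\theta_0^{-2-\sigma}$. For $\theta>1$, the set $E$ is empty by Bernstein's inequality, provided $C_*$ is large. Finally, $h\theta^{-2-\sigma}\approx h^{-1-\sigma}\alpha^{2-p_s}$. $\square$

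This completes the proof of Theorem 2.

## 5. Two transversal waves

From now on $s=1$ and $\theta_0=h^{1/3}$. Put
$$\varepsilon=\frac1{2d},\qquad N=4d+4,\qquad\kappa_\ell(x)=\ell^{-d}\langle x/\ell\rangle^{-N}.$$
A small constant $\delta\le\frac1{100}$ will be fixed in Lemma 7.

Let $\theta_0\le\Theta\le1$ and $m_*=h/(\delta\Theta)$. We say that $v$ is *localized at $\zeta$* if $|\zeta|\le\frac16$ and $v(t)$ has frequencies in $B(\zeta,\delta\Theta)$.

We need a pointwise commutator bound for such $v$. Let $\ell\ge m_*$, and suppose that $W>0$ and $\phi$ satisfy
$$W(x+z)\lesssim\langle z/\ell\rangle^{d+2}W(x),\qquad|\nabla\phi|\lesssim W/\ell,\qquad|\nabla^2\phi|\lesssim W/\ell^2.$$
Then, with $C$ independent of $\delta$,
$$\big|ih^{-1}[a^w,\phi]v-a_\xi(t,x,\zeta)\cdot\nabla\phi\;v\big|\le C\frac{\delta\Theta}\ell\,W\cdot(\kappa_{m_*}*|v|). \tag{7}$$
To prove this, write the commutator term as
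$$\sum_kia_k(x+hk/2)\,\frac{\phi(x+hk)-\phi(x)}h\,v(x+hk).$$
Replace the three factors by $ia_k(x)$, $k\cdot\nabla\phi(x)$ and $e^{ik\cdot\zeta}v(x)$. Up to powers of $\langle k\rangle$, which the decay of $a_k$ absorbs, the three errors are $O(h)$, $O(hW/\ell^2)$ and $O(\delta\Theta\,\kappa_{m_*}*|v|)$. The last bound, and the bound $|v(x+hk)|\lesssim\langle k\rangle^N\kappa_{m_*}*|v|(x)$, follow from the frequency localization. Since $h\le\delta\Theta$ and $h/\ell\le\delta\Theta$, (7) follows.

We will also use that convolution with $\kappa_{m_*}$ is uniformly bounded on $L^2(W\,dx)$ and $L^2(W^2dx)$.

In the next two lemmas, $v$ and $w$ are localized at $\zeta$ and $\zeta'$ with $|\zeta-\zeta'|=\Theta$, and $J$ is an interval with $\Theta\lesssim|J|\le\Theta$.

**Lemma 7.** *If $\delta$ is small enough, then for all $\ell\ge m_*$,*
$$\int_J\iint\Big\langle\frac{x-y}\ell\Big\rangle^{-2}|v(t,x)|^2|w(t,y)|^2\,dx\,dy\,dt\lesssim_\delta\frac\ell\Theta\|v\|_J^2\|w\|_J^2.$$

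*Proof.* Normalize both norms to $1$. By dyadic summation, it suffices to bound the part $|x-y|\le\ell$ for each $\ell\ge m_*$. This is trivial if $\ell\ge\delta\Theta$, so assume $\ell<\delta\Theta$.

Let $\omega=(\zeta-\zeta')/\Theta$. Take $\psi\in C_c^\infty(B(0,2))$ with $0\le\psi\le1$ and $\psi=1$ on $B(0,1)$. Set
$$\Phi(z)=\arctan\Big(\frac{\omega\cdot z}\ell\Big)\psi\Big(\frac z{\delta\Theta}\Big),\qquad W(z)=\Big\langle\frac{\omega\cdot z}\ell\Big\rangle^{-2}\psi\Big(\frac z{\delta\Theta}\Big)+\frac\ell{\delta\Theta}.$$
This pair satisfies the hypotheses of (7), uniformly in $\delta$.

For $|x-y|\le2\delta\Theta$, the vector $V=a_\xi(t,x,\zeta)-a_\xi(t,y,\zeta')$ satisfies $|V|\lesssim\Theta$. By (3), it also satisfies $\omega\cdot V\ge\Theta/2-C\delta\Theta\ge\Theta/4$. Hence, for all $x,y$,
$$V\cdot\nabla\Phi(x-y)\ge\frac\Theta{4\ell}W(x-y)-C_\delta.$$
Let $G(t)=\iint\Phi(x-y)|v(x)|^2|w(y)|^2\,dx\,dy$. Differentiating and applying (7) in each variable gives
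$$G'\ge\Big(\frac14-C\delta\Big)\frac\Theta\ell\iint W(x-y)|v(x)|^2|w(y)|^2-C_\delta-C\|Lv\|-C\|Lw\|.$$
Fix $\delta$ with $C\delta\le\frac18$ and integrate over $J$. Since $|G|\lesssim1$ and $W\ge\frac12$ on $|z|\le\ell$, the lemma follows. $\square$

From now on, constants may depend on $\delta$.

**Lemma 8.** *Let $0<\theta\le\Theta$ and $\alpha^2=(\theta/h)^d$. If $\|w\|_J\lesssim1$, then*
$$\int_{J\times\mathbb R^d}|v|^2\min(|w|,\alpha)^2\lesssim\alpha^2\,h\theta^{-2}\,(\Theta/\theta)^{1-\varepsilon}\,\|v\|_J^2\,\|w\|_J^{2\varepsilon}.$$

*Proof.* Suppose first that $d\le2$. Use $|w|^2\lesssim\kappa_{m_*}*|w|^2$ and Lemma 7 with $\ell=m_*$. This gives
$$\int|vw|^2\lesssim h^{1-d}\Theta^{d-2}\|v\|_J^2\|w\|_J^2,$$
which suffices because $\Theta^{d-2}\le\theta^{d-2}$.

Now let $d\ge3$. We claim that if $\|v\|_J=\|w\|_J=1$, then for every $\vartheta>0$,
$$\int_{\{|w|^2>(\vartheta/h)^d\}}|v|^2\lesssim h\vartheta^{-2}(\Theta/\vartheta)^{1-\varepsilon}. \tag{8}$$
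To deduce the lemma, apply (8) to the normalized functions and put $\vartheta_1=\theta\|w\|_J^{-2/d}$. The layer-cake formula bounds the integral in the lemma by a constant times
$$\alpha^2\|v\|_J^2\int_0^{\vartheta_1}\Big(\frac\vartheta{\vartheta_1}\Big)^dh\vartheta^{-2}\Big(\frac\Theta\vartheta\Big)^{1-\varepsilon}\frac{d\vartheta}\vartheta\lesssim\alpha^2\|v\|_J^2\,h\vartheta_1^{-2}\Big(\frac\Theta{\vartheta_1}\Big)^{1-\varepsilon}.$$
The integral converges because $d-3+\varepsilon>0$. The result suffices because $(3-\varepsilon)/d\ge\varepsilon$.

It remains to prove (8). The set in (8) is empty for $\vartheta\ge C\Theta$, so by monotonicity we may assume $\vartheta\le\Theta$.

*Step 1: local energies.* Put $\theta_1=\max(\vartheta,\theta_0)$ and $\ell=\Theta\theta_1/\delta$. Then $\ell\ge m_*$. Divide $J$ into $\lceil\Theta/\theta_1\rceil$ equal intervals $I$, so that $|I|\approx\theta_1$.

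For $y\in\ell\mathbb Z^d$, let $x_y(t)$ solve $\dot x=a_\xi(t,x,\zeta)$, starting from $y$ at the left end of $J$. The flow is uniformly bi-Lipschitz. So at each time the points $x_y(t)$ are $c\ell$-separated and $C\ell$-dense.

Fix a function $W\approx\langle x\rangle^{-d-2}$ with spectrum in $B(0,1)$ and $|\partial^\beta W|\lesssim\langle x\rangle^{-d-2-|\beta|}$. One obtains it by convolving $\langle x\rangle^{-d-2}$ with a nonnegative band-limited Schwartz function. Put $W_y=W((x-x_y(t))/\ell)$.

For $f=v$ or $f=w$, the function $W_yf$ has frequencies in $|\xi|\le\frac14$. Both $a_\xi(t,x,\zeta)$ and $a_\xi(t,x,\zeta')$ differ from $\dot x_y$ by $O(|x-x_y|+\Theta)$. Hence (7) gives
$$\|[L,W_y]f\|\lesssim(1+\Theta/\ell)\|W_yf\|\lesssim\theta_1^{-1}\|W_yf\|.$$
By Gronwall's inequality,
$$\|W_yf\|_I\lesssim\inf_{t\in I}\|W_yf(t)\|+\|W_yLf\|_{L^1(I;L^2)}. \tag{9}$$

Put $A_{I,y}=\|W_yv\|_I^2$ and $B_{I,y}=\|W_yw\|_I^2$. Both are $O(1)$. We have
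$$\sum_yW_y^2\lesssim1,\qquad\sum_yW_y(x)^2W_y(x')^2\lesssim\langle(x-x')/\ell\rangle^{-2}.$$
By Minkowski's inequality, the squares of the last term in (9) have sum $O(1)$ over $I$ and $y$. So (9) and Lemma 7 give
$$\sum_{I,y}A_{I,y}\lesssim\frac\Theta{\theta_1},\qquad\sum_{I,y}A_{I,y}B_{I,y}\lesssim\frac1{\theta_1}\cdot\frac\ell\Theta+1\lesssim1. \tag{10}$$

*Step 2: one cell.* The cells $\{t\in I,\ |x-x_y(t)|\le C\ell\}$ cover $J\times\mathbb R^d$, and $W_y\ge c_1>0$ on the cell indexed by $(I,y)$. Let $E$ be the part of this cell where $|w|^2>(\vartheta/h)^d$. We may assume $B_{I,y}>0$. Define $\theta'$ by
$$2C_*B_{I,y}\,\theta'^{\,d}=c_1^2\vartheta^d.$$
Then $\theta'\gtrsim\vartheta$, so $|I|\lesssim\max(\theta',\theta_0)$.

Apply (6) with parameter $\theta'$ to $W_yw$ and absorb the last term. This gives $(\theta'/h)^d|E|\lesssim h\theta'^{-2}$. Now apply (6) with the same parameter to $W_yv$:
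$$\int_E|v|^2\lesssim h\theta'^{-2}A_{I,y}\approx h\vartheta^{-2}A_{I,y}B_{I,y}^{2/d}\lesssim h\vartheta^{-2}A_{I,y}B_{I,y}^\varepsilon.$$
By Hölder's inequality and (10), $\sum A_{I,y}B_{I,y}^\varepsilon\lesssim(\Theta/\theta_1)^{1-\varepsilon}$. This proves (8). $\square$

## 6. Summing over frequency scales

Let $u$ be as in Proposition 4, on the time interval $[0,1]$, and put $F=Lu$. Fix a nonzero radial $\eta\ge0$ in $C_c^\infty(B(0,\delta))$. For a given $\Theta$, write
$$\eta_\zeta=\eta\Big(\frac{hD-\zeta}\Theta\Big),\qquad u_\zeta=\eta_\zeta u,\qquad m=h/\Theta,\qquad b=a_m.$$
For $\Theta\le1$, each nonzero $u_\zeta$ is localized at $\zeta$. Define $R_\zeta$ by the transport equation
$$L_bu_\zeta=(\partial_xb)^w\cdot\nabla_\zeta u_\zeta+\Theta^{-1}R_\zeta. \tag{11}$$
Let $q=2/(1-\varepsilon)$. For $j\in\{2,q\}$ put $\|R\|_{(j)}=\big(\int\|R_\zeta\|^j\,\Theta^{-d}d\zeta\big)^{1/j}$.

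**Lemma 9.** *At almost every time,*
$$\|R\|_{(2)}\lesssim\|u\|+\Theta\|F\|,\qquad\int_{\theta_0}^1\|R\|_{(q)}^2\frac{d\Theta}\Theta\lesssim\|u\|^2+\|F\|^2.$$

*Proof.* The contribution of $F$ to $R_\zeta$ is $\Theta\eta_\zeta F$, which satisfies both bounds. The rest is linear in $a$. By the Fourier series defining $a^w$, we may replace $a^w$ by multiplication by a bounded function $A(x)$ with $|\nabla A|\le1$, and $u$ by a translate $f$.

*Step 1: a formula for the remainder.* We have $\eta_\zeta f(x)=\int\check\eta(y)e^{i\zeta\cdot y/\Theta}f(x-my)\,dy$. Hence the term to be estimated is
$$-im^{-1}\eta_\zeta\big((A-A_m)f\big)+i\int\check\eta(y)e^{i\zeta\cdot y/\Theta}(G_yf)(x-my)\,dy,$$
where
$$G_y(x)=m^{-1}\big(A_m(x+my)-A_m(x)\big)-y\cdot\nabla A_m(x+my).$$
The second summand equals $im^{-1}[A_m,\eta_\zeta]f-\Theta\nabla A_m\cdot\nabla_\zeta\eta_\zeta f$, so it has frequencies in $B(\zeta,2\Theta)$. Define
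$$[f]_\ell=\Big(\int\|1_{B(\zeta,2)}(\ell D)f\|^q\,d\zeta\Big)^{1/q}.$$
Since translations commute with Fourier multipliers, the $(q)$-norm of our term is at most a constant times
$$[m^{-1}(A-A_m)f]_m+\int|\check\eta(y)|\,[G_yf]_m\,dy. \tag{12}$$
The same holds with $2$ in place of $q$, and then $[\cdot]_m$ is a multiple of the $L^2$ norm. Since $|A-A_m|\lesssim m$ and $|G_y|\lesssim|y|$, the first bound of the lemma follows.

*Step 2: two properties of $[\cdot]_\ell$.* The quantity $[f]_\ell$ is comparable to the $\ell^q$ norm of the numbers $\|1_Q(D)f\|$, where $Q$ runs over a grid of side $1/\ell$. Therefore
$$[f]_m\lesssim\max(1,\ell/m)^{d(1/2-1/q)}[f]_\ell=\max(1,\ell/m)^{1/4}[f]_\ell. \tag{13}$$
Next, majorize $1_{B(0,2)}$ by some $\tilde\eta\in C_c^\infty$. Minkowski's inequality and the Hausdorff–Young inequality in $\zeta$ give
$$[f]_\ell^2\lesssim\int\Big(\int|\check{\tilde\eta}(y)f(x-\ell y)|^{q'}dy\Big)^{2/q'}dx. \tag{14}$$

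*Step 3: a Carleson measure.* Put $A^{(\ell)}=A_\ell-A_{2\ell}$ and $\beta_\ell=\ell^{-1}(\kappa_\ell*|A^{(\ell)}|^2)^{1/2}$. Since $A^{(\ell)}$ has spectrum in $B(0,1/\ell)$,
$$|\partial^\alpha A^{(\ell)}|\lesssim\ell^{1-|\alpha|}\beta_\ell,\qquad\beta_\ell(x+z)\lesssim\langle z/\ell\rangle^N\beta_\ell(x). \tag{15}$$
The function $\ell^{-1}A^{(\ell)}$ is the convolution of $\nabla A\in L^\infty$ with the $\ell$-dilate of a fixed Schwartz function of mean zero. Hence $|\ell^{-1}A^{(\ell)}|^2\,dx\,d\ell/\ell$ is a Carleson measure [St, Ch. IV].

Translating by $\ell y$ increases its Carleson norm by at most $C\langle y\rangle^d$. So $\beta_\ell^2\,dx\,d\ell/\ell$ is a Carleson measure too. Carleson's embedding theorem [St, Ch. II], with exponent $2/q'>1$, now gives
$$\int_0^\infty c(\ell)^2\frac{d\ell}\ell\lesssim\|f\|^2,\qquad\text{where }c(\ell)^2=\int\beta_\ell^2\,\big(\kappa_\ell*|f|^{q'}\big)^{2/q'}dx. \tag{16}$$
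By (14) and (15), $[Gf]_\ell\lesssim c(\ell)$ whenever $|G|\le\beta_\ell$.

*Step 4: conclusion.* We have $A-A_m=\sum_{j<0}A^{(2^jm)}$, and $m^{-1}|A^{(2^jm)}|\lesssim2^j\beta_{2^jm}$. Similarly $G_y=\sum_{j\ge0}G_{y,j}$, where $G_{y,j}$ is formed with $A^{(2^jm)}$ in place of $A_m$. Taylor's theorem and (15) give
$$|G_{y,j}|\lesssim2^{-j}\langle y\rangle^{N+2}\beta_{2^jm}.$$
By (13), the expression (12) is therefore $\lesssim\sum_{j\in\mathbb Z}2^{-|j|/2}c(2^jh/\Theta)$. The second bound of the lemma follows from (16). $\square$

Let $C_0\ge1$ bound the norm of $(\partial_xb)^w$. For each $\Theta$, partition $[0,1]$ into $\lceil C_0/(\delta\Theta)\rceil$ equal intervals $J$. Schur's test gives $\|[L,\eta_\zeta]\|\lesssim\Theta^{-1}$, so $\|u_\zeta\|_J\lesssim1$. For $\omega\in S^{d-1}$ define
$$\Omega(x,y)=\min(x,y)\max(x,y)^\varepsilon,\qquad\mathcal P(\Theta,\omega)=\sum_J|J|\int\Omega\big(\|u_\zeta\|_J^2,\|u_{\zeta+\Theta\omega}\|_J^2\big)\frac{d\zeta}{\Theta^d}.$$

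**Lemma 10.** *Uniformly in $\omega$, we have $\int_{\theta_0}^1\mathcal P(\Theta,\omega)\,d\Theta/\Theta\lesssim1$.*

*Proof.* Let $\mu_t$ be the measure $\mu_t(B)=\|1_B(hD)u(t)\|^2$. Its total mass is at most $1$.

*Step 1: finite speed in frequency.* By (11) and self-adjointness,
$$\partial_t\|u_\zeta\|^2=\operatorname{div}_\zeta\big\langle(\partial_xb)^wu_\zeta,u_\zeta\big\rangle+2\Theta^{-1}\operatorname{Re}\langle R_\zeta,u_\zeta\rangle.$$
The flux has size at most $C_0\|u_\zeta\|^2$. Integrate over balls shrinking at speed $C_0$, forwards or backwards in time, and apply Gronwall's inequality. Since $C_0|J|\le\delta\Theta$, we get for all $t,t'\in J$
$$\int_{B(\zeta,2\delta\Theta)}\|u_{\xi}(t')\|^2d\xi\lesssim\int_{B(\zeta,3\delta\Theta)}\Big(\|u_\xi(t)\|^2+\frac1{|J|}\int_J\|R_\xi\|^2\Big)d\xi.$$
The left side is $\gtrsim\Theta^d\mu_{t'}(B(\zeta,\delta\Theta))$. In turn, $\mu_{t'}(B(\zeta,\delta\Theta))$ controls $\|u_\zeta(t')\|^2+\Theta^2\|\nabla_\zeta u_\zeta(t')\|^2$. Using (11) and $\|L-L_b\|\lesssim\Theta^{-1}$, we conclude that for every $t\in J$,
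$$\|u_\zeta\|_J^2\lesssim\mu_t(B(\zeta,4\delta\Theta))+\mathcal R_J(\zeta), \tag{17}$$
where
$$\mathcal R_J(\zeta)=\frac1{|J|}\int_J\Big(\|R_\zeta\|^2+\Theta^{-d}\int_{B(\zeta,3\delta\Theta)}\|R_\xi\|^2d\xi\Big)dt.$$

Write $B=B(\zeta,4\delta\Theta)$, $B'=B+\Theta\omega$ and $\mathcal R=\mathcal R_J(\zeta)+\mathcal R_J(\zeta+\Theta\omega)$. Considering separately whether or not $\mathcal R\le\max(\mu_tB,\mu_tB')$, we get from (17)
$$\Omega\big(\|u_\zeta\|_J^2,\|u_{\zeta+\Theta\omega}\|_J^2\big)\lesssim\Omega(\mu_tB,\mu_tB')+\mathcal R\,(\mu_tB+\mu_tB'+\mathcal R)^\varepsilon. \tag{18}$$

*Step 2: the error term.* By the first bound of Lemma 9, the function $\mu_tB+\mu_tB'+\mathcal R$ is bounded in $L^1(\Theta^{-d}d\zeta)$. Apply Hölder's inequality with exponents $q/2$ and $1/\varepsilon$. The integral of the last term of (18) is then
$$\lesssim\|\mathcal R\|_{L^{q/2}(\Theta^{-d}d\zeta)}\lesssim\frac1{|J|}\int_J\|R\|_{(q)}^2\,dt.$$
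By the second bound of Lemma 9, its total contribution is $O(1)$.

*Step 3: the main term.* Fix $t$, write $\mu=\mu_t$, and put
$$D(\xi,\Theta)=\mu(B(\xi,2\Theta))^\varepsilon-\mu(B(\xi,\delta\Theta))^\varepsilon.$$
By telescoping, $\int_0^\infty D(\xi,\Theta)\,d\Theta/\Theta\le\log(2/\delta)$.

The doubled balls $2B$ and $2B'$ are disjoint. Suppose that $\mu(2B)\le\mu(2B')$. For $\xi\in B$ we have $B(\xi,\delta\Theta)\subset2B$ and $2B\cup2B'\subset B(\xi,2\Theta)$. Thus $\mu(B(\xi,\delta\Theta))\le\frac12\mu(B(\xi,2\Theta))$, and so $\max(\mu B,\mu B')^\varepsilon\lesssim D(\xi,\Theta)$. The other case is symmetric. In both cases,
$$\Omega(\mu B,\mu B')\lesssim\int_{B\cup B'}D(\xi,\Theta)\,d\mu(\xi).$$
The integral of the right side against $\Theta^{-d}d\zeta\,d\Theta/\Theta$ is $O(1)$. Averaging (18) over $t\in J$ completes the proof. $\square$

## 7. Proof of Proposition 4(b)

Let $p=2+6/d$. By Bernstein's inequality, $u\in L^p([0,1]\times\mathbb R^d)$. Let $\mathcal M$ be the Hardy–Littlewood maximal operator in $x$, and let $\mathcal G=\{\mathcal Mu\le\Lambda|u|\}$. For a large constant $\Lambda$, the maximal theorem gives
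$$\int|u|^p\le2\int_{\mathcal G}|u|^p.$$

**Decomposition of $u^2$.** The function $\Psi(\xi)=\int_{S^{d-1}}(\eta*\eta)(\xi+\omega)\,d\omega$ is radial, nonnegative and supported in $\frac12<|\xi|<2$. Normalize $\eta$ so that $\int_0^\infty\Psi(\xi/\Theta)\,d\Theta/\Theta=1$ for $\xi\ne0$. Then
$$\Psi_0(\xi)=1-\int_1^\infty\Psi(\xi/\Theta)\frac{d\Theta}\Theta$$
belongs to $C_c^\infty$. Comparing bilinear Fourier multipliers, we get for every $\theta>0$
$$u^2=H^0_\theta+\int_\theta^\infty\int_{S^{d-1}}H_{\Theta,\omega}\,d\omega\,\frac{d\Theta}\Theta,$$
where
$$H_{\Theta,\omega}=\int u_\zeta\,u_{\zeta+\Theta\omega}\frac{d\zeta}{\Theta^d},\qquad H^0_\theta=\int\check\Psi_0(y)\,u\Big(x-\frac{hy}\theta\Big)u\Big(x+\frac{hy}\theta\Big)dy.$$
Here $H_{\Theta,\omega}=0$ for $\Theta>1$. By Cauchy–Schwarz, $|H_\theta^0|\le C_1(\theta/h)^d$.

The region $|u|^2\le2C_1(\theta_0/h)^d$ contributes $\lesssim(\theta_0/h)^3=h^{-2}$ to $\int|u|^p$. The rest of $\mathcal G$ is the union of the sets
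$$E_\theta=\mathcal G\cap\{2C_1(\theta/h)^d<|u|^2\le2C_1(2\theta/h)^d\},\qquad\theta=2^j\theta_0\le1,\quad j\ge0.$$
Put $\alpha^2=(\theta/h)^d$. On $E_\theta$ we have $|u^2-H_\theta^0|\ge C_1\alpha^2$. So Cauchy–Schwarz gives
$$\alpha^4|E_\theta|\lesssim\int_\theta^1\int_{S^{d-1}}\Big(\frac\Theta\theta\Big)^{\varepsilon/2}\Big(\int_{E_\theta}|H_{\Theta,\omega}|^2\Big)d\omega\,\frac{d\Theta}\Theta. \tag{19}$$

**Local orthogonality.** Fix $t,\Theta,\omega$, and put $m=h/\Theta$. Choose a maximal $m$-separated set $\{x_i\}$ in the time-$t$ slice of $E_\theta$. Let $\phi_i=\phi((x-x_i)/m)$, where $\phi$ is a band-limited Schwartz function with $|\phi|\ge1$ on the unit ball.

The function $\phi_iu_\zeta u_{\zeta+\Theta\omega}$ has frequencies in $B(2\zeta,C\Theta)$. By Plancherel and Cauchy–Schwarz,
$$\|\phi_iH_{\Theta,\omega}\|^2\lesssim\int\|\phi_iu_\zeta u_{\zeta+\Theta\omega}\|^2\frac{d\zeta}{\Theta^d}.$$
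Since $\mathcal Mu(x_i)\lesssim\alpha$, we have $|u_\zeta(x)|\lesssim\langle(x-x_i)/m\rangle^{d+1}\alpha$ for every $\zeta$. Hence
$$|u_\zeta(x)|\lesssim\langle(x-x_i)/m\rangle^{d+1}\min(|u_\zeta(x)|,\alpha).$$
The decay of $\phi_i$ absorbs the polynomial factors. Summing over $i$ and integrating in $t$ gives
$$\int_{E_\theta}|H_{\Theta,\omega}|^2\lesssim\int\!\!\int_0^1\!\!\int\min(|u_\zeta|,\alpha)^2\min(|u_{\zeta+\Theta\omega}|,\alpha)^2\,dx\,dt\,\frac{d\zeta}{\Theta^d}.$$

**Conclusion.** On each interval $J$, apply Lemma 8, taking for $v$ whichever of $u_\zeta$ and $u_{\zeta+\Theta\omega}$ has the smaller norm $\|\cdot\|_J$. Since $|J|\approx\Theta$,
$$\int_{E_\theta}|H_{\Theta,\omega}|^2\lesssim\alpha^2h\theta^{-3}(\theta/\Theta)^\varepsilon\,\mathcal P(\Theta,\omega).$$
Insert this in (19) and use $\alpha^{p-2}=(\theta/h)^3$:
$$\int_{E_\theta}|u|^p\lesssim\alpha^p|E_\theta|\lesssim h^{-2}\int_\theta^1\int_{S^{d-1}}\Big(\frac\theta\Theta\Big)^{\varepsilon/2}\mathcal P(\Theta,\omega)\,d\omega\,\frac{d\Theta}\Theta.$$
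The sum over dyadic $\theta\le\Theta$ is geometric, so Lemma 10 gives $\int|u|^p\lesssim h^{-2}$. This proves Proposition 4(b), and with it Theorem 1 and Corollary 3. $\square$

## References

[AC] A. Ascanelli, S. Coriasco, *Fourier integral operators algebra and fundamental solutions to hyperbolic systems with polynomially bounded coefficients on $\mathbb R^n$*, J. Pseudo-Differ. Oper. Appl. 6 (2015).

[CNS] J.-C. Cuenin, N. N. Nguyen, X. Su, *Spectral cluster bounds for orthonormal functions on manifolds with nonsmooth metrics*, arXiv:2505.05904.

[GT] D. Geba, D. Tataru, *Dispersive estimates for wave equations*, Comm. PDE 30 (2005), 849–880.

[KST1] H. Koch, H. F. Smith, D. Tataru, *Sharp $L^q$ bounds on spectral clusters for Hölder metrics*, Math. Res. Lett. 14 (2007), 77–85.

[KST2] H. Koch, H. F. Smith, D. Tataru, *Subcritical $L^p$ bounds on spectral clusters for Lipschitz metrics*, Math. Res. Lett. 15 (2008); arXiv:0709.2764.

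[KST3] H. Koch, H. F. Smith, D. Tataru, *Sharp $L^p$ bounds on spectral clusters for Lipschitz metrics*, Amer. J. Math. 136 (2014); arXiv:1207.2417.

[Ku] H. Kumano-go, *Pseudo-Differential Operators*, MIT Press, 1981.

[PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[Sm1] H. F. Smith, *Spectral cluster estimates for $C^{1,1}$ metrics*, Amer. J. Math. 128 (2006), 1069–1103.

[Sm2] H. F. Smith, *Sharp $L^2\to L^q$ bounds on spectral projectors for low regularity metrics*, Math. Res. Lett. 13 (2006), 967–974.

[SS1] H. F. Smith, C. D. Sogge, *On Strichartz and eigenfunction estimates for low regularity metrics*, Math. Res. Lett. 1 (1994), 729–737.

[SS2] H. F. Smith, C. D. Sogge, *On the $L^p$ norm of spectral clusters for compact manifolds with boundary*, Acta Math. 198 (2007), 107–153.

[So] C. D. Sogge, *Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds*, J. Funct. Anal. 77 (1988).

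[St] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.

[TVV] T. Tao, A. Vargas, L. Vega, *A bilinear approach to the restriction and Kakeya conjectures*, J. Amer. Math. Soc. 11 (1998).
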